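\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\mathrm d}

\begin{document}

\title[Young's law for global solutions]{Young's law for global solutions to the thin-film equation in the partial wetting regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a droplet governed by the thin-film equation $\partial_th+\partial_y(m(h)\partial_y^3h)=0$ with a prescribed nonzero contact angle, where $m(h)=h^3+\lambda^{3-n}h^n$ or $m(h)=h^n$ and $n\in(0,3)$. For nonlinear mobilities, solutions attaining this angle have been known only for short times or small data, while the known global weak solutions retain the angle condition in a weak form. For compactly supported $H^1$ data of any size, we construct global solutions which attain the angle pointwise at both ends of the support for almost every time.

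\medskip

For a single droplet and $n\in[2,3)$ we prove that, for almost every time, there is no other contact point, that the contact lines move continuously, and that the droplet converges exponentially to an equilibrium. For $n\in[2,\frac52)$, which includes Navier slip, Young's law holds on an open set of times of full measure, and the kinematic condition holds pointwise for almost every time. Part of the proof applies the coordinates used by Gnann and Wisse for traveling waves to arbitrary profiles of bounded dissipation.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{The free-boundary problem for a droplet}
A viscous droplet of height $h=h(t,y)$, which wets the moving interval $(Y_-,Y_+)$ of a flat solid, obeys in lubrication approximation
\begin{subequations}\label{tfe}
\begin{align}
\partial_th+\partial_y\left(m(h)\partial_y^3h\right)&=0&&\text{for }t>0\text{ and }Y_-<y<Y_+,\label{pde}\\
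h&=0&&\text{for }t>0\text{ and }y=Y_\pm,\\
\partial_yh&=\mp k&&\text{for }t>0\text{ and }y=Y_\pm,\label{young}\\
\lim_{y\to Y_\pm}\tfrac{m(h)}{h}\partial_y^3h&=\tfrac{\d Y_\pm}{\d t}&&\text{for }t>0.\label{kin}
\end{align}
\end{subequations}
The mobility is $m(h)=h^3+\lambda^{3-n}h^n$, with slip length $\lambda>0$ and exponent $n\in(0,3)$. The value $n=2$ corresponds to Navier slip (see \cite{ODB} for the derivation). Condition \eqref{young} is Young's law. The constant $k$ is fixed by the surface tensions, and $k>0$ is the partial wetting regime. By the kinematic condition \eqref{kin}, the contact lines $Y_\pm$ move with the fluid velocity $u:=h^{-1}m(h)\partial_y^3h$.

\subsection{Classical versus weak solutions}
For $k=0$, global solutions with large data which attain the contact angle for almost every time have been available since \cite{BF,BBD,BP}. For $k>0$, the results fall into two groups.

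The first concerns solutions that meet the boundary conditions pointwise. Kn\"upfer \cite{K11,K15} proved well-posedness near a wedge and for short times, and Degtyarev \cite{Deg} treated short times in higher dimensions. Relaxation of small perturbations of steady states is known for the linear mobility $m(h)=h$ \cite{Ess,MMT}.

The second group concerns large data and all times. Otto \cite{Otto} constructed weak solutions with prescribed angle for $m(h)=h$, using a Wasserstein gradient-flow structure that is specific to this mobility. For nonlinear mobilities, Bertsch, Giacomelli, and Karali \cite{BGK} and Mellet \cite{Mel} obtained weak solutions as limits of problems with a disjoining pressure. Chiricotto and Giacomelli \cite{CG} constructed weak solutions in the presence of contact-line friction. In these three works the condition at the contact line survives in a weak form, for instance through an energy inequality. The related difficulty of identifying the wetted set of a limit is pointed out in \cite[\S1]{DM}. To our knowledge, it has remained open for every nonlinear mobility whether a large droplet admits a global evolution that attains \eqref{young}. Recent accounts of the literature are given in \cite{GLN,TC}.

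There are two obstacles. The angle of an approximate solution may be carried by a thin film or a satellite droplet that disappears in the limit. Furthermore, the film may touch down in the interior with zero slope. The purpose of this paper is to remove the first obstacle for all $n\in(0,3)$ and the second for $n\in[2,3)$.

\section{Setting and main result}
In this section we normalize the problem, rewrite Young's law, and state the theorem. From now on, subscripts $t$, $y$, and $\mu$ denote derivatives.

\subsection{Energy and dissipation}
Rescaling $h$, $y$, and $t$ by $\lambda$, $\lambda/k$, and $\lambda/k^4$ leads to $k=\lambda=1$. In order to include homogeneous mobilities, we take
\[
k=1,\qquad m(h)=h^n+\nu h^3\quad\text{with }\nu\ge0,\qquad\kappa:=\min\left\{\tfrac12,\tfrac{3-n}2\right\}.
\]
For a nonnegative, compactly supported $h\in H^1(\R)\setminus\{0\}$, let $Y_-$ and $Y_+$ be the minimum and the maximum of its support. Energy and dissipation are
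\[
E[h]:=\frac12\int_{Y_-}^{Y_+}\left(h_y^2+1\right)\d y,\qquad D[h]:=\int_{\{h>0\}}m(h)h_{yyy}^2\,\d y.
\]
The same formula defines $E$ for functions given only on an interval $[Y_-,Y_+]$.

We fix an initial datum $h_0$ and put $M:=\int h_0\,\d y$, $E_1:=E[h_0]+1$, and $A:=2(1+E_1)$. A nonnegative function on $[Y_-,Y_+]$ with mass $M$, energy at most $E_1$, and boundary values at most $1$ satisfies
\begin{equation}\label{basic}
h\le\tfrac A2,\qquad\tfrac MA\le L:=Y_+-Y_-\le2E_1,\qquad|h(y)-h(y')|\le(2E_1|y-y'|)^{\frac12}.
\end{equation}
Constants $c,C>0$ depend only on $n$, $\nu$, $M$, and $E_1$, unless stated otherwise.

\subsection{Young's law in new coordinates}
Put $\theta:=h_y$. Where $h$ is strictly monotone, we regard $\psi:=\theta^2$ as a function of the height $H$, so that $\psi'=2h_{yy}$. Gnann and Wisse \cite{GW} write the traveling-wave equation for $\psi$ as a dynamical system in $\ln H$ for which the contact line is a hyperbolic fixed point. The waves obeying Young's law lie on its unstable manifold \cite[Lemma~3.2]{GW}, whose tangent plane is given by $\psi-H\psi'=1$.

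The left-hand side of this relation coincides with a quantity that makes sense for any profile, monotone or not:
\begin{equation}\label{J}
J:=h_y^2-2hh_{yy}=\psi-H\psi'.
\end{equation}
It satisfies
\begin{equation}\label{riccati}
J_y=-2hh_{yyy},\qquad\theta_y=\frac{\theta^2-J}{2h}.
\end{equation}
By the first identity, bounded dissipation makes $J$ nearly constant near a contact line. The second is then a Riccati equation with hyperbolic equilibria near $\theta=\pm1$. In this way a bound on the dissipation can take the place of the traveling-wave equation.

\subsection{The truncated problem}
We cut the droplet off at a height $\delta\in(0,1]$ and impose the natural boundary condition $J=1$ there:
\begin{subequations}\label{trunc}
\begin{align}
h_t+(hu)_y=0,\qquad u&=h^{-1}m_\eps(h)h_{yyy}&&\text{for }Y_-<y<Y_+,\\
h=\delta,\qquad J=1,\qquad u&=\tfrac{\d Y_\pm}{\d t}&&\text{at }y=Y_\pm.
\end{align}
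\end{subequations}
Here $0<\eps\le\delta/8$ and $m_\eps(h):=m(h)\chi(h/\eps)$, where $\chi$ is a fixed smooth nondecreasing function on $(0,\infty)$ with $\chi(s)=s^4$ for $s\le\frac12$ and $\chi(s)=1$ for $s\ge1$.

\subsection{The main result}
\begin{theorem}\label{main}
Let $n\in(0,3)$ and $\nu\ge0$, and let $h_0\in H^1(\R)\setminus\{0\}$ be nonnegative with compact support. There is a continuous function $h\ge0$ on $[0,\infty)\times\R$, smooth in $\{t>0,\,h>0\}$, with $h(0)=h_0$ and
\begin{equation}\label{weak}
\iint h\xi_t\,\d y\,\d t+\iint_{\{h>0\}}m(h)h_{yyy}\xi_y\,\d y\,\d t=0\qquad\text{for all }\xi\in C_c^\infty((0,\infty)\times\R).
\end{equation}
For every $t\ge0$, the function $h(t)\in H^1(\R)$ has compact support and mass $M$, and $E[h(t)]+\int_0^tD[h(s)]\,\d s\le E[h_0]$. Moreover, the following holds.
\begin{enumerate}
\item[(a)] For almost every $t>0$, $h(t)$ is of class $C^{1,\kappa}$ in a neighborhood of $Y_\pm(t)$ relative to $[Y_-(t),Y_+(t)]$, and $h_y=\mp1$ at $y=Y_\pm(t)$.
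\item[(b)] Suppose that
\begin{equation}\label{single}
n\in[2,3)\qquad\text{and}\qquad h_0^{\frac32-n}\in L^1_{\mathrm{loc}}\big((Y_-(0),Y_+(0))\big).
\end{equation}
\begin{itemize}
\item[i)] For every $t$, the support of $h(t)$ is $[Y_-(t),Y_+(t)]$. For almost every $t$ we have $\{h(t)>0\}=(Y_-(t),Y_+(t))$, so that Young's law holds on all of $\partial\{h(t)>0\}$.
\item[ii)] The functions $Y_\pm$ are continuous on $[0,\infty)$ and locally H\"older continuous on $(0,\infty)$.
\item[iii)] There are $Y_\pm^\infty\in\R$ with $Y_+^\infty-Y_-^\infty=\sqrt{6M}$ such that, for $t\ge0$,
\[
|Y_\pm(t)-Y_\pm^\infty|+\|h(t)-h_\infty\|_{H^1(\R)}\le Ce^{-ct},\qquad h_\infty:=\frac{(y-Y_-^\infty)_+(Y_+^\infty-y)_+}{\sqrt{6M}}.
\]
\end{itemize}
\item[(c)] Suppose \eqref{single} and $n<\frac52$. There is an open set $\mathcal T\subset(0,\infty)$, whose complement in $(0,\infty)$ is a bounded null set, such that $\{h(t)>0\}=(Y_-(t),Y_+(t))$ and the conclusion of {\rm(a)} hold for every $t\in\mathcal T$. Furthermore, $Y_\pm\in H^1_{\mathrm{loc}}(\mathcal T)$, and for almost every $t>0$ we have $u(t)\in H^1(Y_-(t),Y_+(t))$ and \eqref{kin}.
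\end{enumerate}
\end{theorem}

The integrability in \eqref{single} holds whenever $\{h_0>0\}$ is an interval. For $n<\frac52$ it also admits several droplets that touch with nonzero slopes. No smallness and no initial contact angle are assumed. For Navier slip, the theorem thus gives a global solution that satisfies all four equations of \eqref{tfe} pointwise for almost every time. The angle condition is stronger than in \cite{BGK,Mel}. In contrast to \cite{Ess,MMT}, the relaxation result holds for nonlinear mobilities and far from equilibrium.

We do not prove uniqueness, and we do not exclude touchdown on a null set of times. For $n\ge\frac52$, the kinematic condition is obtained only in the form \eqref{weak}. Without \eqref{single}, nothing is claimed about zeros between $Y_-$ and $Y_+$. In particular, the collision of separated droplets is not treated.

Apart from the coordinates of \cite{GW}, we use several earlier ideas. Raising the height at the free boundary to a small positive value follows \cite{CG}, where $J$ also occurs in the energy balance. The modified mobility goes back to \cite{BF}. Our entropy is the endpoint of the family used in \cite{BBD,BP} for zero contact angle, and positivity for almost every time is deduced from entropy estimates in \cite{BBD}. Here we localize the entropy in the mass variable, which makes it insensitive to the motion of the contact lines. Lagrangian coordinates were used in partial wetting in \cite{MMT}, and differential relations between energy and dissipation in \cite{Ess}. Lipschitz bounds in terms of the dissipation appear in \cite{DM}. In \cite{TC} the dissipation is used to control a profile whose structure near the contact point is assumed. Part (c) is modeled on Leray's structure theorem \cite{Leray}.

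\subsection{Outline}
In \S\ref{sec:static} we analyze a single profile by means of \eqref{riccati}. Estimates for the evolution \eqref{trunc} are derived in \S\ref{sec:dyn}, and \S\ref{sec:proof} contains the passage to the limit. Global solutions to \eqref{trunc} are constructed in Appendix~\ref{app}.

\section{The profile near the contact line}\label{sec:static}
There is no time variable in this section.

\subsection{The Riccati equation}
Suppose that $0<h\le A$ on an interval $I$ and $\int_Ih^nh_{yyy}^2\,\d y\le D$. Since $h^{-n}\le Ch^{2\kappa-3}$, \eqref{riccati} and the Cauchy--Schwarz inequality give
\begin{equation}\label{osc}
\operatorname{osc}_IJ\le CD^{\frac12}\Big(\int_Ih^{2\kappa-1}\,\d y\Big)^{\frac12}.
\end{equation}
In particular,
\begin{equation}\label{osc2}
\operatorname{osc}_IJ\le CD^{\frac12}H^\kappa\qquad\text{if }\theta\ge2^{-\frac12}\text{ and }h\le H\text{ on }I.
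\end{equation}
We first show that a profile which falls below the unstable equilibrium $\theta=1$ turns around and descends.

\begin{lemma}\label{turn}
There is $c_1>0$ with the following property. Let $h\in H^3_{\mathrm{loc}}([y_1,y_2))$ with $0<h\le A$ and $\int_{y_1}^{y_2}h^nh_{yyy}^2\,\d y\le D$. Put $H_1:=h(y_1)$ and assume
\[
\theta(y_1)\le2^{-\frac12},\qquad|J(y_1)-1|\le\tfrac18,\qquad D^{\frac12}H_1^\kappa\le c_1.
\]
Then $|J-J(y_1)|\le CD^{1/2}H_1^\kappa$ on $[y_1,y_2)$, and there is $y_*\in[y_1,y_2]$ with $y_*-y_1\le CH_1$ such that
\[
e^{-2}H_1\le h\le e^2H_1\quad\text{on }[y_1,y_*),\qquad\theta\le-2^{-\frac12}\quad\text{on }[y_*,y_2).
\]
\end{lemma}
\begin{proof}
Let $[y_1,y_3)$ be the maximal subinterval on which $|J-1|<\frac14$. On it, \eqref{riccati} gives $\theta_y\le-\frac1{8h}$ wherever $\theta^2\le\frac12$. Hence $\theta$ decreases until it reaches $(-\infty,-2^{-1/2}]$, and it then remains in this set. Let $y_*$ be the entrance point, or $y_*:=y_3$ if there is none.

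On $[y_1,y_*)$ we have $\d y\le8h|\d\theta|$ and $|\d\ln h|\le8|\theta||\d\theta|$. Thus $\ln h$ increases by at most $2$ while $\theta>0$, and decreases by at most $2$ while $\theta<0$. This gives the bounds on $h$, and $y_*-y_1\le8\sqrt2e^2H_1$. Consequently
\[
\int_{y_1}^{y_3}h^{2\kappa-1}\,\d y\le CH_1^{2\kappa}+\sqrt2\int_0^{e^2H_1}H^{2\kappa-1}\,\d H\le CH_1^{2\kappa}.
\]
By \eqref{osc}, $|J-J(y_1)|\le CD^{1/2}H_1^\kappa\le\frac1{16}$ on $[y_1,y_3)$ if $c_1$ is small. Therefore $y_3=y_2$.
\end{proof}

\subsection{Characterization of the flanks}
Let $0<8\eps\le\delta\le1$. We call a positive function $h\in C^3([Y_-,Y_+])$ \emph{admissible} if it has mass $M$ and energy at most $E_1$, if $h=\delta$ and $J=1$ at $Y_\pm$, and if
\begin{equation}\label{neck}
|h_y|<\tfrac12\qquad\text{at every point where }h=\eps.
\end{equation}

\begin{proposition}\label{flank}
There is $c_0>0$ with the following property. Let $h$ be admissible with $\int m_\eps(h)h_{yyy}^2\,\d y\le D_0$, and suppose
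\begin{equation}\label{eta}
2\delta\le\eta:=c_0(1+D_0)^{-\frac1{2\kappa}}.
\end{equation}
Then, going inward from either endpoint, $h$ rises monotonically from $\delta$ to $\eta$. On these two intervals, which we call the \emph{flanks},
\begin{equation}\label{flankest}
|\psi-1|\le\tfrac12,\qquad|J-1|\le\tfrac18,\qquad|\psi-1|+h|h_{yy}|\le C(h/\eta)^\kappa.
\end{equation}
Each flank has length at least $\eta/3$ and mass at least $\eta^2/4$.
\end{proposition}
\begin{proof}
By symmetry we consider $Y_-$. Let $y_1\ge Y_-$ be the first point at which $\theta\notin(\sqrt{1/2},\sqrt{3/2})$. By Rolle's theorem it exists and $y_1<Y_+$. Put $H_1:=h(y_1)\ge\delta$. From \eqref{osc2} we get
\begin{equation}\label{Jflank}
|J-1|\le CD_0^{\frac12}h^\kappa\le Cc_0^\kappa(h/\eta)^\kappa\qquad\text{on }[Y_-,y_1].
\end{equation}
We claim that $H_1\ge\eta$ if $c_0$ is small. Suppose $H_1<\eta$, so that $D_0^{1/2}H_1^\kappa\le c_0^\kappa$ and $|J(y_1)-1|\le\frac18$.

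First let $\theta(y_1)\ge\sqrt{3/2}$. Then $H_1\psi'(H_1)\ge\frac38$ by \eqref{J}. To the right of $y_1$, as long as $\theta\ge1$, we have $m_\eps(h)=m(h)$ and
\[
|\psi'(H)-\psi'(H_1)|\le2\int|h_{yyy}|\,\d y\le CD_0^{\frac12}\Big(\int_{H_1}^\infty\tilde H^{2\kappa-3}\,\d\tilde H\Big)^{\frac12}\le\frac{Cc_0^\kappa}{H_1}\le\frac1{8H_1}.
\]
Hence $\theta$ keeps increasing, and $\theta\ge1$ up to $Y_+$. This contradicts $h(Y_+)=\delta$.

Now let $\theta(y_1)\le\sqrt{1/2}$. Let $y_2$ be the first point to the right of $y_1$ at which $h=\eps$, or $y_2:=Y_+$ if there is none. Lemma~\ref{turn} applies on $[y_1,y_2)$. If $h(y_2)=\eps$, then $y_*<y_2$ because $\eps<e^{-2}H_1$. Thus $\theta(y_2)\le-2^{-1/2}$, which contradicts \eqref{neck}. If $y_2=Y_+$, then $h\le e^2H_1$ everywhere and $L\le CH_1$. Thus $M\le Cc_0^2$, which is false for small $c_0$.

This proves the claim, and with \eqref{Jflank} the first two bounds in \eqref{flankest}. By \eqref{J},
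\[
\frac{\d}{\d H}\,\frac{\psi-1}H=\frac{1-J}{H^2}.
\]
Integrating from $H$ to $\eta$ and using \eqref{Jflank} gives $|\psi-1|\le\frac H{2\eta}+C(H/\eta)^\kappa$. The bound on $2hh_{yy}=\psi-J$ follows. The bounds on length and mass follow from $\theta\le\sqrt{3/2}$ and $\delta\le\eta/2$.
\end{proof}

\subsection{Profiles meeting Young's law}
A \emph{Young profile} is a function $h\in C^1([Y_-,Y_+])$ which is positive and locally $H^3$ in the interior, has mass $M$, energy at most $E_1$, and finite dissipation, and satisfies $h\to0$, $h_y\to\mp1$, and $hh_{yy}\to0$ as $y\to Y_\pm$.

For any $h\in H^1_0(Y_-,Y_+)$ of mass $M$, let
\[
P:=6ML^{-3}(y-Y_-)(Y_+-y),\qquad N:=\|(h-P)_y\|_{L^2(Y_-,Y_+)}.
\]
Since $P_{yy}$ is constant and $P$ has mass $M$, we have $\int P_y(h-P)_y\,\d y=0$. Therefore
\begin{equation}\label{split}
E[h]=\tfrac12N^2+\Phi(L),\qquad\Phi(L):=6M^2L^{-3}+\tfrac12L.
\end{equation}
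The function $\Phi$ attains its minimum $E_\infty$ at $\sqrt{6M}\le2E_1$, and $\Phi''\ge c$ on $(0,2E_1]$.

\begin{lemma}\label{static}
Every Young profile satisfies
\[
\max|h_y|^5\le C(1+D[h])\qquad\text{and}\qquad E[h]-E_\infty\le CD[h].
\]
\end{lemma}
\begin{proof}
Write $D=D[h]$. For the first bound, we may assume $\Theta:=\max|\theta|>2$ and, by reflection, $\theta(y_0)=\Theta$ at an interior point $y_0$. Let $y_1<y_0$ be the nearest point with $\theta=\Theta/2$. Since $\psi'=0$ at the height $h(y_0)$, Taylor's formula for $\psi$ gives
\[
\tfrac34\Theta^2\le2\int_{y_1}^{y_0}h|h_{yyy}|\,\d y\le2D^{\frac12}\Big(\frac2\Theta\int_0^AH^{2-n}\,\d H\Big)^{\frac12}.
\]
Hence $\Theta^5\le CD$.

For the second bound, we may assume that $D$ is small, because $E[h]\le E_1$. Let now $y_1$ be the first point with $\theta=2^{-1/2}$. We apply \eqref{osc2} on $(Y_-,y_1]$ and Lemma~\ref{turn} on $[y_1,Y_+)$. With $d:=\min\{y-Y_-,Y_+-y\}$, this yields
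\[
|J-1|\le CD^{\frac12}\qquad\text{and}\qquad h\ge cd\qquad\text{on }(Y_-,Y_+).
\]
The function $F:=\int_{Y_-}^y(h-P)\,\d\tilde y$ vanishes at both endpoints and obeys $|F|\le Nd^{3/2}$. Since $h_{yy}=o(1/d)$, two integrations by parts produce no boundary terms, and
\[
N^2=\int h_y(h-P)_y\,\d y=\int h_{yyy}F\,\d y\le CD^{\frac12}N\Big(\int d^{3-n}\,\d y\Big)^{\frac12}.
\]
Thus $N^2\le CD$. Furthermore,
\[
L+O(D^{\frac12})=\int J\,\d y=3\int h_y^2\,\d y=3N^2+36M^2L^{-3}.
\]
As $2L\Phi'(L)=L-36M^2L^{-3}$, we obtain $|\Phi'(L)|\le CD^{1/2}$. Uniform convexity gives $\Phi(L)-E_\infty\le CD$, and \eqref{split} concludes the proof.
\end{proof}

\section{Estimates for the truncated problem}\label{sec:dyn}
In this section $\delta$ is small, and $h$ is a positive solution to \eqref{trunc} on a time interval $[0,T)$ with $T<\infty$. It is smooth for $t>0$ and attains its initial datum as in Proposition~\ref{exist}. The datum has mass $M$ and energy at most $E_1$, and it is bounded below by $\delta$. We write $E:=E[h(t)]$ and $D:=\int m_\eps(h)h_{yyy}^2\,\d y$. A dot denotes the material derivative $\partial_t+u\partial_y$. Mass is conserved, and the mass variable
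\[
\mu(t,y):=\int_{Y_-(t)}^yh(t,\tilde y)\,\d\tilde y\in[0,M]
\]
satisfies $\dot\mu=0$ and $\d\mu=h\,\d y$.

\subsection{Energy and dissipation}
\begin{lemma}\label{ident}
With $g(h):=h/m_\eps(h)$, we have $\frac{\d E}{\d t}=-D$ and
\begin{equation}\label{dD}
\frac{\d D}{\d t}=-2\int h^2u_{yy}^2\,\d y-4\int Ju_y^2\,\d y+\int h^2g'(h)u^2u_y\,\d y.
\end{equation}
\end{lemma}
\begin{proof}
Put $z:=u_y$. From $\dot h=-hz$ and the rule $(f_y)^\cdot=(\dot f)_y-zf_y$ we obtain
\[
\dot\theta=-2\theta z-hz_y,\qquad(h_{yy})^\cdot=-3h_{yy}z-3\theta z_y-hz_{yy},\qquad\dot J=2(h^2z_y)_y-4Jz.
\]
The endpoints move with velocity $u$, so the boundary conditions imply $z=\dot J=0$ there. Therefore
\[
\frac{\d E}{\d t}=\int\left(\theta\dot\theta+\tfrac12(\theta^2+1)z\right)\d y=\frac12\int(1-J)z\,\d y=\frac12\int J_yu\,\d y=-D.
\]
In the mass variable, $gu=h_{yyy}=-\frac12J_\mu$ and $D=\int_0^Mgu^2\,\d\mu$. Hence
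\[
\frac{\d D}{\d t}=-\int_0^M\left(u\dot J_\mu+\dot gu^2\right)\d\mu=\int\left(z\dot J+h^2g'(h)u^2z\right)\d y.
\]
Inserting $\dot J$ and integrating by parts gives \eqref{dD}.
\end{proof}

In particular, \eqref{basic} holds at all times.

\begin{lemma}\label{growth}
Let $n\in[2,\frac52)$, let $\eta$ be given by \eqref{eta}, and let $\delta\le\rho\le\eta/2$. Suppose that at some time $t>0$ the profile $h$ is admissible, $D\le D_0$, and $h\ge\rho$ between the flanks. Then at this time
\[
\frac{\d D}{\d t}+\|u\|_{H^1(Y_-,Y_+)}^2\le C(D_0,\rho).
\]
\end{lemma}
\begin{proof}
In this proof constants may depend on $D_0$ and $\rho$, and $\|\cdot\|$ is the $L^2$ norm. We have $h\ge\delta$ everywhere, so $m_\eps(h)=m(h)$. Using $n\ge2$, we find
\[
|h^2g'(h)|\le Ch^{2-n},\qquad c\|u\|^2\le\int h^{2-n}u^2\,\d y\le C,\qquad\|u\|_{L^\infty}^2\le C(1+\|u_y\|).
\]
The set $I:=\{h\ge\rho\}$ is an interval of length at least $\eta/3$. Outside $I$ we have $J\ge\frac78$, and $|J|\le C$ everywhere by \eqref{osc}. By interpolation on $I$, the sum of the first two terms on the right of \eqref{dD} is at most
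\[
-3\|u_y\|^2+C\|u_y\|_{L^2(I)}^2-2\rho^2\|u_{yy}\|_{L^2(I)}^2\le-3\|u_y\|^2+C.
\]
The last term is at most $C\|u_y\|(\int h^{4-2n}u^4\,\d y)^{1/2}$. For $0<r<\rho$, the set $\{h<r\}$ lies in the flanks. Splitting the integral at the height $r$ and using $n<\frac52$, we get
\[
\int h^{4-2n}u^4\,\d y\le Cr^{5-2n}(1+\|u_y\|)^2+Cr^{2-n}(1+\|u_y\|).
\]
For small fixed $r$, the last term of \eqref{dD} is thus at most $2\|u_y\|^2+C$.
\end{proof}

\subsection{An entropy localized in the mass variable}
Put $v:=\sqrt h$ and
\[
G(h):=\int_h^A\frac{(r-h)r^{-\frac12}}{m_\eps(r)}\,\d r,\qquad\Lambda(h):=m_\eps(h)\big(G(h)-hG'(h)\big)=m_\eps(h)\int_h^A\frac{r^{\frac12}}{m_\eps(r)}\,\d r.
\]
For $\zeta\in C_c^\infty((0,M))$ with $0\le\zeta\le1$, let $\varphi:=\zeta^4$ and $\omega:=|\zeta'|^2+|\zeta''|$. These functions are always evaluated at $\mu(t,y)$. We define
\[
S:=\int\varphi G(h)\,\d y,\qquad R:=\int\varphi vv_{yy}^2\,\d y,\qquad W:=\int\left(\omega h^{\frac32}h_y^2+\omega^2h^{\frac{11}2}\right)\d y.
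\]
By \eqref{basic} and the energy bound, $W\le C(\zeta)$.

\begin{lemma}\label{entropy}
Let $K\ge1$ be such that $\Lambda+h|\Lambda'|\le Kh^{3/2}$ wherever $\mu\in\operatorname{supp}\zeta'$. Then
\[
\frac{\d S}{\d t}+2R\le CK^2W.
\]
If $n\ge2$, one can take $K=C$ for all $\zeta$, $\delta$, and $\eps$.
\end{lemma}
\begin{proof}
Since $\dot\mu=0$ and $\partial_y\varphi=h\varphi'$,
\[
\frac{\d S}{\d t}=\int\varphi(G-hG')u_y\,\d y=\int\varphi h^{-\frac12}h_yh_{yyy}\,\d y-\int\varphi'\Lambda h_{yyy}\,\d y.
\]
We insert
\[
h^{-\frac12}h_yh_{yyy}=\left(4vv_yv_{yy}+\tfrac83v_y^3\right)_y-4vv_{yy}^2,\qquad h_{yyy}=(2vv_{yy})_y+4v_yv_{yy}
\]
and integrate by parts. In the resulting term $-\frac83\int\varphi'v^2v_y^3\,\d y=-\frac89\int\varphi'(v^3)_yv_y^2\,\d y$ we integrate by parts once more. This gives
\[
\frac{\d S}{\d t}+4R=\frac89\int\varphi''v^5v_y^2\,\d y+\int\Big(2\varphi''v^3\Lambda+\varphi'\big(4v^2\Lambda'-4\Lambda-\tfrac{20}9v^3\big)v_y\Big)v_{yy}\,\d y.
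\]
As $(\varphi')^2\le C\omega\varphi$ and $(\varphi'')^2\le C\omega^2\varphi$, Young's inequality yields the estimate.

If $n\ge2$, then $m_\eps(r)/r^2$ is nondecreasing, so $\Lambda\le h^2\int_h^\infty r^{-3/2}\,\d r=2h^{3/2}$. Moreover, $h\Lambda'=(hm_\eps'/m_\eps)\Lambda-h^{3/2}$ and $0\le hm_\eps'/m_\eps\le C$.
\end{proof}

\begin{corollary}\label{necks}
Let $n\in(0,3)$. Then $h$ is bounded below on $[0,T)$ by a positive constant depending on $\delta$, $\eps$, and $T$. If $\eps\le c\delta^3$, the set of times in $(0,T)$ at which \eqref{neck} fails has measure at most $C(\delta)(1+T)\sqrt\eps$.
\end{corollary}
\begin{proof}
By \eqref{basic}, $h\ge\delta/2$ wherever $\min\{\mu,M-\mu\}\le\mu_\delta:=\delta^3/(16E_1)$. Choose $\zeta=1$ on $[\mu_\delta,M-\mu_\delta]$. Then $\varphi=1$ on $\{h<\delta/2\}$. Since $m_\eps=m$ on $[\delta/2,A]$, both $K$ and $S(0)$ are bounded independently of $\eps$. Lemma~\ref{entropy} gives
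\begin{equation}\label{Sdelta}
\sup_{t<T}S+\int_0^TR\,\d t\le C(\delta)(1+T).
\end{equation}
For $h\le\eps/4$ we have $G(h)\ge c(\eps)h^{-2}$. By the H\"older bound in \eqref{basic}, $S$ therefore grows at least like $|\ln\min h|$ as $\min h\to0$. This proves the lower bound.

Suppose that \eqref{neck} fails at $y_0$. After a reflection, $v(y_0)=\sqrt\eps$ and $v_y(y_0)\ge p:=1/(4\sqrt\eps)$. Let $[y_0,y_1]$ be the maximal interval starting at $y_0$ on which $v_y\ge p/2$ and $h\le\delta/2$. If $h(y_1)=\delta/2$, then
\[
2E_1\ge\int_{y_0}^{y_1}4v^2v_y^2\,\d y\ge2p\int_{\sqrt\eps}^{\sqrt{\delta/2}}v^2\,\d v\ge c\,\delta^{\frac32}\eps^{-\frac12},
\]
which is impossible if $\eps/\delta^3$ is small. Hence $v_y(y_1)=p/2$, and
\[
\frac{p^2}4\le\Big(\int_{y_0}^{y_1}|v_{yy}|\,\d y\Big)^2\le2E_1\eps^{-\frac12}R.
\]
Thus $R\ge c\eps^{-1/2}$ at such a time, and \eqref{Sdelta} gives the bound on the measure.
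\end{proof}

\section{Proof of the main result}\label{sec:proof}
We first construct $h$ and identify its contact angle. We then study its support and its long-time behavior, and finally the kinematic condition.

\subsection{Passage to the limit}
Let $\delta_j:=2^{-j}$ with $j$ large. Choose nonnegative $f_j\in C_c^\infty((Y_-(0),Y_+(0)))$ within distance $\delta_j$ of $h_0$ in $H^1$ and in $L^\infty$. On $[Y_-(0),Y_+(0)]$ we take the initial datum $\delta_j+\beta_jf_j$, where $\beta_j\to1$ is chosen to give mass $M$. For large $j$ this datum is at least $\max\{\delta_j,h_0/2\}$, and its energy tends to $E[h_0]$.

Let $h_j$ be the global solution from Proposition~\ref{exist} with $\delta=\delta_j$ and $\eps=\eps_j$. The associated quantities carry the index $j$. By Corollary~\ref{necks}, we can choose $\eps_j$ so small that $h_j(t)$ is admissible for all $t\in(0,j)$ outside a set of measure $2^{-j}$. By the Borel--Cantelli lemma,
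\begin{equation}\label{BC}
\text{for almost every }t>0,\ h_j(t)\text{ is admissible for all large }j.
\end{equation}
We extend $h_j$, $\theta_j$, and $q_j:=h_ju_j$ by zero to $y\in\R$, and we put $\mu_j:=\int_{-\infty}^yh_j\,\d\tilde y$.

\begin{proposition}\label{limit}
Along a subsequence, which we fix from now on, $h_j\to h$ uniformly on $[0,T]\times\R$ for every $T$, and $E_j(t)\to\bar E(t)$ for every $t$. The limit has the properties stated before part {\rm(a)} of Theorem~\ref{main}, and
\begin{equation}\label{holder}
\|h(t)-h(s)\|_{L^\infty}\le C|t-s|^{\frac18}.
\end{equation}
With $\bar D(t):=\liminf_jD_j(t)$, we have for $0\le s<t$
\begin{equation}\label{bars}
E[h(t)]\le\bar E(t),\qquad D[h(t)]\le\bar D(t),\qquad\int_s^t\bar D\,\d\tilde t\le\bar E(s)-\bar E(t).
\end{equation}
\end{proposition}
\begin{proof}
By the kinematic condition in \eqref{trunc}, $\partial_th_j+\partial_yq_j=0$ in the sense of distributions on $(0,\infty)\times\R$. Moreover, $\|q_j(t)\|_{L^2}^2\le CD_j(t)$ and $\int_0^\infty D_j\,\d t\le E_1$. The center of mass $\bar y_j$ therefore obeys
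\begin{equation}\label{center}
|\bar y_j(t)-\bar y_j(s)|\le C(t-s)^{\frac12}\big(E_j(s)-E_j(t)\big)^{\frac12}.
\end{equation}
Together with \eqref{basic}, this bounds the supports on bounded time intervals.

By \eqref{basic}, $|h_j(t,y)-h_j(t,y')|\le C|y-y'|^{1/2}+\delta_j$. Mollifying in $y$ at the scale $r$ and using the equation, we find
\[
|h_j(t,y)-h_j(s,y)|\le C\big(r^{\frac12}+\delta_j+r^{-\frac32}|t-s|^{\frac12}\big).
\]
We take $r=|t-s|^{1/4}$. The Arzel\`a--Ascoli argument gives uniform convergence and \eqref{holder}, and Helly's theorem gives $\bar E$. Note that $\mu_j\to\mu:=\int_{-\infty}^yh\,\d\tilde y$ uniformly as well.

On compact subsets of $\{t>0,\,h>0\}$, $\partial_y^3h_j$ is bounded in $L^2$, so $q_j\rightharpoonup m(h)h_{yyy}$ there. On $\{t\le T,\,h=0\}$ we have $m_{\eps_j}(h_j)\to0$ uniformly, so $q_j\to0$ in $L^2$. This proves \eqref{weak}. In $\{t>0,\,h>0\}$, the function $\mu$ solves $\mu_t+m(h)\mu_{yyyy}=0$ with a positive H\"older continuous coefficient. Interior Schauder theory gives smoothness, as in \cite{BF}.

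For each $t$, $\theta_j(t)$ is the derivative of $(h_j-\delta_j)\mathbf 1_{[Y_-^j,Y_+^j]}$, so it converges weakly in $L^2$ to $h_y(t)$. Also $\limsup Y_-^j\le Y_-$ and $\liminf Y_+^j\ge Y_+$. Now \eqref{bars} follows from lower semicontinuity and Fatou's lemma. Since $\bar E(0)=E[h_0]$, it implies the energy inequality.
\end{proof}

\begin{lemma}[contact angle]\label{angle}
Let $t>0$. Suppose that, along some further subsequence, $h_j(t)$ is admissible and $D_j(t)\le D_0$. Then $Y_\pm^j(t)\to Y_\pm(t)$ along it, and $h(t)$ has the properties in Theorem~\ref{main}{\rm(a)}. If in addition $h(t)>0$ on $(Y_-(t),Y_+(t))$, then $h(t)$ is a Young profile, $E[h(t)]=\bar E(t)$, and $\theta_j(t)\to h_y(t)$ in $L^2(\R)$ along the whole sequence.
\end{lemma}
\begin{proof}
For large $j$ in the subsequence, Proposition~\ref{flank} applies with a fixed $\eta$. On $[Y_-^j,Y_-^j+\eta/3]$ it gives
\[
h_j\ge2^{-\frac12}(y-Y_-^j),\qquad|\partial_y^2h_j|\le C(\eta)(y-Y_-^j)^{\kappa-1},\qquad|\theta_j(Y_-^j)-1|\le C(\eta)\delta_j^\kappa.
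\]
By the first bound, $h(t)$ is positive immediately to the right of any accumulation point of $Y_-^j$, while it vanishes to the left. Hence $Y_-^j\to Y_-$. By the other two bounds, $h_j(t,Y_-^j+\cdot)$ is bounded in $C^{1,\kappa}([0,\eta/3])$, and its limit has slope $1$ at the origin. The same argument applies at $Y_+$.

Suppose that $h(t)$ is positive in the interior. Then $h_j(t)$ is bounded in $H^3$, and converges in $C^2$, on compact subsets of $(Y_-,Y_+)$. Thus \eqref{flankest} passes to the limit, and $h(t)$ is a Young profile. Since $\theta_j$ is bounded on the flanks, $E_j(t)\to E[h(t)]$ along the subsequence. Hence $\bar E(t)=E[h(t)]$. Both summands of the energy are lower semicontinuous along the whole sequence, so both converge. The weak convergence of $\theta_j(t)$ is therefore strong.
\end{proof}

\subsection{The support and the long-time behavior}
From now on we assume \eqref{single}. The definition of $G$ gives
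\begin{equation}\label{Gbounds}
G_j(H)\ge cH^{\frac32-n}\quad\text{for }0<H\le\tfrac A2,\qquad G_j(H)\le CH^{\frac32-n}\quad\text{for }\eps_j\le H\le A.
\end{equation}

\begin{lemma}[positivity]\label{positive}
For every $t$, $h(t)>0$ almost everywhere in $(Y_-(t),Y_+(t))$. For almost every $t$, this holds everywhere in $(Y_-(t),Y_+(t))$.
\end{lemma}
\begin{proof}
For integers $i\ge4/M$, choose $\zeta$ equal to $1$ on $[\frac1i,M-\frac1i]$. For large $j$, the support of $\varphi(\mu_j(0,\cdot))$ lies in a fixed compact subset of $(Y_-(0),Y_+(0))$. Hence $S_j(0)$ is bounded, by \eqref{single}, \eqref{Gbounds}, and $h_j(0)\ge h_0/2$. By Lemma~\ref{entropy},
\[
\limsup_{j\to\infty}\Big(\sup_{t\le T}S_j+\int_0^TR_j\,\d t\Big)<\infty\qquad\text{for all }i\text{ and }T.
\]
Fatou's lemma gives $\int\varphi(\mu)h^{3/2-n}\,\d y<\infty$ for every $t$. Since $(Y_-,Y_+)=\{0<\mu<M\}$, the first claim follows.

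By Fatou's lemma in time, for almost every $t$ and every $i$ there is a subsequence along which $R_j(t)$ is bounded. The interval $I_j:=\{\frac1i\le\mu_j\le M-\frac1i\}$ has length at least $M/A$. Because $n\ge2$, we have $\int_{I_j}v_j^{-1}\,\d y\le CS_j$. Consequently
\[
\int_{I_j}|\partial_y^2v_j|\,\d y\le R_j^{\frac12}\Big(\int_{I_j}v_j^{-1}\,\d y\Big)^{\frac12}
\]
is bounded. As $v_j$ is bounded, it is Lipschitz on $I_j$ with a constant $B$ independent of $j$. Then
\[
CS_j\ge\int_0^{M/(2A)}\frac{\d r}{\min_{I_j}v_j+Br},
\]
so $\min_{I_j}v_j$ stays away from zero. Thus $h(t)>0$ on $\{\frac1i<\mu<M-\frac1i\}$ for every $i$.
\end{proof}

We call $t>0$ \emph{good} if $\bar D(t)<\infty$, $h_j(t)$ is admissible for all large $j$, and $h(t)>0$ on $(Y_-(t),Y_+(t))$. Almost every time is good. At a good time, all conclusions of Lemma~\ref{angle} hold.

\begin{lemma}[continuity of the contact lines]\label{cont}
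Theorem~\ref{main}{\rm(b)\,ii)} holds.
\end{lemma}
\begin{proof}
Fix $\zeta_1\in C_c^\infty((\frac14,2))$ with $0\le\zeta_1\le1$ and $\zeta_1=1$ on $[\frac12,1]$. For small $\sigma>0$ take $\zeta:=\zeta_1(\cdot/\sigma)$, so that $\omega\le C\sigma^{-2}$. The functions $W_j$ are bounded uniformly in $j$ and $t$. At good times they converge to the corresponding integral $W$ for $h$, by Lemma~\ref{angle}. With $\Theta:=\max|h_y|$ we have $h^2\le2\Theta\mu$. Hence Lemma~\ref{static} gives, at good times,
\begin{equation}\label{West}
W\le C\sigma^{-\frac34}\Theta^{\frac94}\le C\sigma^{-\frac34}(1+\bar D)^{\frac9{20}}.
\end{equation}

Let $\tau:=C_1\sigma^\kappa\le1$ and $t>\tau$. By \eqref{bars}, there is a good time $s\in(t-\tau,t)$ with $\bar D(s)\le E_1/\tau$. Along a subsequence, Proposition~\ref{flank} applies to $h_j(s)$ with $\eta\ge c\tau^{1/(2\kappa)}$. We fix $C_1$ so large that $\eta^2/4\ge2\sigma$. Then the support of $\varphi(\mu_j(s,\cdot))$ lies in the left flank, and $h_j^2\ge c\sigma$ on it. By \eqref{Gbounds}, $S_j(s)\le C\sigma^{5/4-n/2}$.

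We integrate Lemma~\ref{entropy} over $(s,t)$ and let $j\to\infty$. Using \eqref{West} and H\"older's inequality, we obtain at time $t$
\[
\int_{\{\sigma/2\le\mu\le\sigma\}}h^{\frac32-n}\,\d y\le C\sigma^{\frac54-\frac n2}+C\sigma^{-\frac34}\tau^{\frac{11}{20}}.
\]
Let $\ell$ be the length of the domain of integration. By Jensen's inequality, the left-hand side is at least $\ell^{n-1/2}(\sigma/2)^{3/2-n}$. Since $\kappa=\frac{3-n}2$ and $2\le n<3$,
\[
\ell^{n-\frac12}\le C\sigma^{\frac n2-\frac14}+C\sigma^{n-\frac94+\frac{11}{40}(3-n)}\le C\sigma^{\frac1{40}},\qquad\text{and so}\qquad\ell\le C\sigma^{\frac1{100}}.
\]
Summing over $\sigma,\sigma/2,\sigma/4,\dots$ shows that $\mu(t,y)>\sigma$ for $y>Y_-(t)+C\sigma^{1/100}$.

By \eqref{holder} and \eqref{basic}, $|\mu(t,y)-\mu(t',y)|\le C|t-t'|^{1/8}$. We choose $\sigma$ equal to this bound. For $t,t'\ge t_0>0$, with $|t-t'|$ small in terms of $t_0$, it follows that
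\[
Y_-(t')\le Y_-(t)+C|t-t'|^{\frac1{800}}.
\]
Exchanging $t$ and $t'$ gives local H\"older continuity of $Y_-$. The proof for $Y_+$ is the same.

As $t\downarrow0$, uniform convergence gives $\limsup Y_-(t)\le Y_-(0)$, $\liminf Y_+(t)\ge Y_+(0)$, and $\liminf\|h_y(t)\|_{L^2}\ge\|\partial_yh_0\|_{L^2}$. Together with $E[h(t)]\le E[h_0]$, this forces $Y_\pm(t)\to Y_\pm(0)$.
\end{proof}

\begin{lemma}[relaxation]\label{relax}
Theorem~\ref{main}{\rm(b)\,iii)} holds.
\end{lemma}
\begin{proof}
At good times, Lemmas~\ref{static} and \ref{angle} give $\bar E-E_\infty\le C\bar D$. Since $\bar E$ is nonincreasing, \eqref{bars} implies
\[
(1+c)\big(\bar E(t+1)-E_\infty\big)\le\bar E(t)-E_\infty.
\]
Hence $0\le E[h(t)]-E_\infty\le\bar E(t)-E_\infty\le Ce^{-ct}$ for all $t$. By \eqref{split}, both $N$ and $|L-\sqrt{6M}|$ decay exponentially. Passing to the limit in \eqref{center} and summing over unit time intervals, we see that the center of mass converges exponentially. It differs from the center of mass $\frac12(Y_-+Y_+)$ of $P$ by at most $CN$. Thus $Y_\pm$ converge exponentially to limits $Y_\pm^\infty$. Finally,
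\[
\|h-h_\infty\|_{H^1(\R)}\le CN+C\textstyle\sum_\pm|Y_\pm-Y_\pm^\infty|^{\frac12}.\qedhere
\]
\end{proof}

\subsection{Intervals of regularity}
\begin{lemma}\label{regular}
Let $n\in[2,\frac52)$, let $t_0$ be good, let $D_0\ge\bar D(t_0)+2$, and define $\eta$ by \eqref{eta}. Let $\rho\in(0,\eta/4]$ be such that $h(t_0)\ge2\rho$ on the convex hull of $\{h(t_0)\ge\eta/2\}$. There is $\tau=\tau(D_0,\rho)>0$ such that $h(t)$ is a Young profile for every $t\in I:=(t_0,t_0+\tau)$ and $Y_\pm\in H^1(I)$. For almost every $t\in I$, we have $u(t)\in H^1(Y_-,Y_+)$ and \eqref{kin}.
\end{lemma}
\begin{proof}
Choose $\tau$ so small that $\tau C(D_0,\rho)<1$ for the constant of Lemma~\ref{growth}, and that the right-hand side of \eqref{holder} is at most $\rho/2$ for $|t-s|\le\tau$. Pass to a subsequence for which $\delta_j\le\rho$, $h_j(t_0)$ is admissible, $D_j(t_0)\le D_0-1$, and $\|h_j(t)-h(t_0)\|_{L^\infty}\le\rho$ for $t\in\bar I$.

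Suppose that $t\in\bar I$ satisfies
\begin{equation}\label{boot}
h_j(t)\text{ is admissible}\qquad\text{and}\qquad D_j(t)\le D_0.
\end{equation}
The upper ends of the flanks of $h_j(t)$ lie in $\{h(t_0)\ge\eta/2\}$, so $h_j(t)\ge\rho$ between the flanks. Therefore $\min h_j(t)=\delta_j>\eps_j$ on $[Y_-^j,Y_+^j]$, and Lemma~\ref{growth} applies.

Let $t_1$ be the supremum of the times in $\bar I$ up to which \eqref{boot} holds. By continuity and Lemma~\ref{growth}, $\min h_j(t_1)=\delta_j$ and $D_j(t_1)<D_0$. Near $t_1$, condition \eqref{neck} is then vacuous and \eqref{boot} persists. Hence \eqref{boot} holds on all of $\bar I$, and
\[
\int_I\|u_j\|_{H^1(Y_-^j,Y_+^j)}^2\,\d t\le D_0.
\]
For every $t\in I$, Lemma~\ref{angle} gives $Y_\pm^j(t)\to Y_\pm(t)$. The lower bounds on and between the flanks show that $h(t)$ is positive on $(Y_-,Y_+)$. Thus $h(t)$ is a Young profile.

Let $(-B,B)$ contain all supports for $t\in I$, and extend $u_j$ to $(-B,B)$ by its boundary values. A subsequence converges weakly in $L^2(I;H^1(-B,B))$ to some $\bar u$. On $\{h>0\}$ we have $\bar u=u$, by the proof of Proposition~\ref{limit}. Since $\partial_yu_j=0$ outside $[Y_-^j,Y_+^j]$ and $Y_\pm^j\to Y_\pm$ pointwise, $\bar u_y=0$ outside $[Y_-,Y_+]$. Therefore
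\[
\frac{\d Y_\pm^j}{\d t}=u_j(\cdot,\pm B)\rightharpoonup\bar u(\cdot,\pm B)=\bar u(\cdot,Y_\pm)\qquad\text{in }L^2(I).
\]
This proves $Y_\pm\in H^1(I)$ and \eqref{kin}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The solution is given by Proposition~\ref{limit}. By \eqref{BC} and \eqref{bars}, the hypothesis of Lemma~\ref{angle} holds for almost every $t$, which proves (a). Part (b) consists of Lemmas~\ref{positive}, \ref{cont}, and \ref{relax}.

For (c), note that a number $\rho$ as in Lemma~\ref{regular} exists at every good time. Let $\mathcal T$ be the union of all intervals $I$ provided by that lemma. A good time outside $\mathcal T$ is the left endpoint of a component of $\mathcal T$, so there are at most countably many of them. Hence $\mathcal T$ has full measure.

It remains to show that $\mathcal T$ contains all large times. Take $D_0=3$ and $\rho=\eta/8$. For large $t_0$ we have $\|h(t_0)-h_\infty\|_{L^\infty}\le\eta/8$. Since $h_\infty$ is concave on its support, Lemma~\ref{regular} then applies with one and the same $\tau$ to every large good $t_0$ with $\bar D(t_0)\le1$. As $\bar D$ is integrable on $(0,\infty)$, the interval $(t-\tau,t)$ contains such a $t_0$ whenever $t$ is large.
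\end{proof}

\appendix
\section{Existence of solutions to the truncated problem}\label{app}
We use the following standard result \cite[\S\S5.1--5.2]{PS}. Let $X_1$ be densely embedded in $X_0$, and let $V$ be open in the trace space $(X_0,X_1)_{1/2,2}$. Let $(\mathcal A,\mathcal F)\colon V\to\mathcal L(X_1,X_0)\times X_0$ be smooth, and suppose that each $\mathcal A(f)$ has maximal $L^2$-regularity on bounded time intervals. Then, for every datum in $V$, the equation $f_t+\mathcal A(f)f=\mathcal F(f)$ has a maximal solution on an interval $[0,T_*)$. It belongs to $H^1(0,T;X_0)\cap L^2(0,T;X_1)\cap C([0,T];V)$ for $T<T_*$, and to $C^\infty((0,T_*);X_1)$. If $T_*<\infty$, it has no limit in $V$ as $t\uparrow T_*$.

\begin{proposition}\label{exist}
Let $n\in(0,3)$, let $\delta$ be small, and let $0<\eps\le\delta/8$. Consider a smooth datum on a compact interval which is at least $\delta$, equals $\delta$ at the endpoints, and has mass $M$ and energy at most $E_1$. Then \eqref{trunc} has a positive solution for all $t\ge0$. It is smooth for $t>0$, the functions $Y_\pm$ are continuous on $[0,\infty)$, and, as a function of $\mu$, it attains the datum in $H^2(0,M)$.
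\end{proposition}
\begin{proof}
We regard $w:=\frac23h^{3/2}$ as a function of $(t,\mu)$. Then
\[
J=-2h^{\frac52}w_{\mu\mu},\qquad u=h^{-1}m_\eps(h)\big(h^{\frac52}w_{\mu\mu}\big)_\mu,\qquad w_t=-h^{\frac52}u_\mu.
\]
Problem \eqref{trunc} thus takes the form
\begin{subequations}\label{lag}
\begin{align}
w_t+a_0w_{\mu\mu\mu\mu}+a_1w_\mu w_{\mu\mu\mu}+\left(a_2w_{\mu\mu}+a_3w_\mu^2\right)w_{\mu\mu}&=0&&\text{for }0<\mu<M,\label{lagpde}\\
w=\tfrac23\delta^{\frac32},\qquad w_{\mu\mu}&=-\tfrac12\delta^{-\frac52}&&\text{at }\mu=0,M,\label{lagbc}
\end{align}
\end{subequations}
where the $a_i$ are smooth functions of $w>0$ and $a_0=h^4m_\eps(h)>0$. Conversely, a solution to \eqref{lag} yields one to \eqref{trunc} through $\frac{\d Y_-}{\d t}=u|_{\mu=0}$ and $y=Y_-+\int_0^\mu h^{-1}\,\d\tilde\mu$.

Let $w_*$ be the quadratic polynomial meeting \eqref{lagbc}, and put $f:=w-w_*$. We take
\[
X_0:=L^2(0,M),\qquad X_1:=\{f\in H^4:f=f_{\mu\mu}=0\text{ at }\mu=0,M\}.
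\]
The trace space is $H^2\cap H^1_0$, and $V$ is its subset on which $w>0$. Let
\[
\mathcal A(f):=a_0\partial_\mu^4+a_1w_\mu\partial_\mu^3+\left(a_2w_{\mu\mu}+a_3w_\mu^2\right)\partial_\mu^2,\qquad\mathcal F(f):=-\mathcal A(f)w_*.
\]
The operator $a_0\partial_\mu^4$ is self-adjoint and positive in $L^2(a_0^{-1}\d\mu)$. The other terms are bounded from $H^3$ to $L^2$ and hence of lower order. Thus $\mathcal A(f)$ has maximal regularity, and we obtain a solution on $[0,T_*)$. Solving \eqref{lagpde} for the highest derivative shows inductively that it is smooth in $(t,\mu)$ for $t>0$.

Suppose $T_*<\infty$. Lemma~\ref{ident} and Corollary~\ref{necks} apply on $[0,T_*)$. They bound $w$ from above and away from zero, and they give $\|w_\mu\|_{L^2}^2=\int h_y^2\,\d y\le2E_1$. In the rest of the proof, constants may depend on $\delta$, $\eps$, and $T_*$. With $Z:=1+\|\partial_\mu^4f\|_{L^2}$, the Gagliardo--Nirenberg inequalities yield
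\[
\|w_\mu\|_{L^\infty}\le CZ^{\frac16},\quad\|w_{\mu\mu}\|_{L^2}\le CZ^{\frac13},\quad\|w_{\mu\mu}\|_{L^\infty}\le CZ^{\frac12},\quad\|w_{\mu\mu\mu}\|_{L^\infty}\le CZ^{\frac56}.
\]
The terms with $a_1$, $a_2$, and $a_3$ in \eqref{lagpde} are therefore bounded in $L^2$ by $CZ^{5/6}$. Testing with $\partial_\mu^4f$ gives
\[
\frac{\d}{\d t}\|f_{\mu\mu}\|_{L^2}^2+c\|\partial_\mu^4f\|_{L^2}^2\le C.
\]
Hence $f\in H^1(0,T_*;X_0)\cap L^2(0,T_*;X_1)$, and $f$ has a limit in $V$ as $t\uparrow T_*$. This contradiction shows that $T_*=\infty$.
\end{proof}

\end{document}
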